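\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}

\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hfill$\square$\vskip 2ex}
\newcommand{\g}{\mathfrak g}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\ch}{\mathsf c}
\newcommand{\ZK}{Z^{\rm Kon}}
\newcommand{\ZL}{Z^{\rm LMO}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\bx}{\boxtimes}

\title{From the Jacobiator to Quantum Groups:\\
Perturbative Chern--Simons Theory\\ and the LMO Invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

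\begin{abstract}
\noindent
The Jacobiator of the Lie 2-algebra $\g_\hbar$ is the cubic vertex of
Chern--Simons theory. Placing it at the vertices of graphs and
integrating over configuration spaces gives an invariant of framed
links in rational homology 3-spheres. Quantum groups give another such
invariant. We prove that the universal forms of these two invariants
are equal to all orders. First we show that the Bott--Taubes anomaly
vanishes in every degree above one, so that configuration space
integrals for links in $S^3$ give the Kontsevich integral. We then
prove a surgery formula for configuration space integrals, and deduce
that the Kontsevich--Kuperberg--Thurston invariant equals the
Le--Murakami--Ohtsuki invariant, with or without a link. It follows
that the Feynman expansion built from $\g_\hbar$ gives the quantum
group invariants at exactly $q=e^{1/\hbar}$.
\end{abstract}

\section{Introduction}

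A simple Lie algebra $\g$ can be deformed in several ways, and each
of them uses the 3-cocycle $\langle x,[y,z]\rangle$. Baez and Crans
\cite{BC} made $\hbar$ times this cocycle into the Jacobiator of a Lie
2-algebra $\g_\hbar$. They asked for a direct link between $\g_\hbar$,
affine Lie algebras and quantum groups, and pointed to Chern--Simons
theory as the reason to expect one. A link to affine Lie algebras was
soon found using path groups \cite{BCSS}. Our subject is the link to
quantum groups.

Witten's work \cite{W} says what this link should be. The Jacobiator
is the only interaction in the Chern--Simons action, so the
Feynman expansion about the trivial connection is a sum over trivalent
graphs with a copy of the Jacobiator at each vertex. The coefficient
of a graph is an integral over the positions of its vertices. The sum
ought to be the invariant that Reshetikhin and Turaev \cite{RT} obtain
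from the quantum group.

Each side of this prediction has a universal form, in which graphs take
the place of tensors. On the Feynman side it is an invariant $Z(M,L)$
of a framed link $L$ in a rational homology sphere $M$, developed by
Axelrod and Singer, Kontsevich, Bott and Taubes, Altschuler and
Freidel, Kuperberg and Thurston, Lescop and others
\cite{AS,K2,BT,AF,KT,L2}. On the quantum group side it is the
Kontsevich integral \cite{K1,LM}, which comes from the
Knizhnik--Zamolodchikov equation of the affine Lie algebra, together
with its extension $\ZL(M,L)$ to 3-manifolds \cite{LMO,BGRT}. We prove
that
\[ Z(M,L)=\ZL(M,L). \]

Whether this holds has been asked since the 1990s, both for links in
$S^3$ and for manifolds with no link; see \cite{KT,O1,L2}. To our
knowledge both cases have remained open. For links in $S^3$, Poirier
and Lescop \cite{P,L1} showed that the difference is controlled by one
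series $\alpha$, the `anomaly'. Its vanishing above degree one was
announced in a preprint of Yang \cite{Y}, but is recorded in \cite{L2}
as a conjecture, known in even degrees and in degrees 3 and 5. For
manifolds, the two invariants agree in degree one. They also
distinguish the same rational homology spheres with a given order of
first homology, by work of Moussard \cite{Mo} and the splitting
formulas of Lescop and Massuyeau \cite{L2,Ma}.

We start in Section \ref{diagrams} with the algebra of graphs in which
the invariants take their values. In Section \ref{invariants} we
recall the invariants themselves.

In Section \ref{anomaly} we prove that the anomaly vanishes above
degree one. Poirier expressed it by integrals attached to two parallel
lines. Once the heights of all vertices are fixed, what remains of such
an integral lives on a complex manifold. The complex structure
exchanges angles with logarithms of lengths, and after this exchange
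the integral is zero by Stokes' theorem. The exchange is borrowed from
Kontsevich's proof of his vanishing lemma for points in the plane
\cite{K3}; see also Khovanskii \cite{Kh}.

In Section \ref{surgery} we study surgery on a knot. We stretch the
boundary of its tubular neighborhood into a long neck, and choose a
propagator for which no vertex can contribute from the middle of the
neck. The integrals then factor, and surgery becomes contraction with
a universal series that we call a `kernel'. Propagators adapted to a
decomposition were used by Kuperberg, Thurston and Lescop to find the
leading terms of surgery formulas \cite{KT,L2}. Gluing formulas of
this general shape are also the theme of the program of Cattaneo, Mnev
and Reshetikhin \cite{CMR}.

We never compute the kernel. In Section \ref{comparison} we show
instead that topological invariance allows only one, which proves the
main result, Theorem \ref{main}. In Section \ref{quantum} we return to
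$\g_\hbar$, and in Section \ref{conclusions} we list some questions that
remain.

{\bf Note:} Manifolds and links are smooth and oriented, and
coefficients are real unless we say otherwise. All series are formal.
We write $\omega_{S^2}$ for the rotation-invariant 2-form on $S^2$ with
integral one.

\section{Jacobi Diagrams} \label{diagrams}

Only two properties of the Jacobiator matter to us: its antisymmetry
and the cocycle condition. These can be imposed directly on graphs,
where they are called the AS and IHX relations. A third relation, STU,
says that the components of a link carry representations.

\begin{defn}
Let $X$ be a compact oriented 1-manifold. A {\bf Jacobi diagram} on $X$
is a finite graph with three kinds of vertices:
\begin{itemize}
\item trivalent vertices, each with a cyclic order of its half-edges,
\item univalent vertices placed on $X$,
\item univalent vertices labelled by colors $x,y,\dots$, called {\bf legs}.
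\end{itemize}
Its {\bf degree} is half its number of vertices. We consider series of
diagrams, finite in each degree, modulo the AS, IHX and STU relations.
The series without legs form the space $\A(X)$. The series with $X$
empty and with legs of a single color form the space $\B$.
\end{defn}

A diagram is {\bf closed} if all its vertices are trivalent; the
simplest is the theta graph $\Theta$. A {\bf strut} is an edge joining
two legs. We write $xy$ for the strut with colors $x$ and $y$, and $x^2$
for $xx$. Products of diagrams are disjoint unions, except that $\#$
denotes multiplication along a component of $X$. We write $\ch$ for a
single chord on an interval.

We use the following standard facts \cite{BN,BGRT}.
\begin{enumerate}
\item[(J1)] Averaging over all ways of placing the $x$-legs on a new
interval is an isomorphism. We use it silently to trade intervals for
colors, and we count trivalent vertices after making this trade. The
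product $\#$ then becomes disjoint union plus terms with more trivalent
vertices. Closing up the interval gives $\B\cong\A(S^1)$.

\item[(J2)] There is a coproduct which divides the components of a
diagram into two sets, and (J1) respects it. When $X$ is empty, the
group-like series are the exponentials of series of connected diagrams.

\item[(J3)] A diagram vanishes if two legs of one color meet the same
trivalent vertex. A diagram in $\B$ vanishes if it has exactly one leg.

\item[(J4)] The {\bf contraction} $\langle D,D'\rangle_x$ is the sum
over all ways of gluing all the $x$-legs of $D$ to all those of $D'$.
It is compatible with the coproduct. It converges if either series is
free of struts $x^2$, because by (J3) a diagram in that series has no
more $x$-legs than other vertices. For $u\in\B$, the contraction
$\langle u,D\rangle_x$ depends only on the series obtained from $D$ by
closing the interval $x$ into a circle.
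\end{enumerate}

The {\bf strut part} of a series is its part with no trivalent vertices.

\section{Two Invariants} \label{invariants}

\subsection{Configuration space integrals}

Let $M$ be a rational homology sphere. Choose a point $\infty\in M$ and
identify a punctured neighborhood of it with the end of $\R^3$. Choose
also a parallelization $\tau$ of $M-\{\infty\}$ that is standard near
$\infty$. The space of pairs of distinct points of $M-\{\infty\}$ has a
compactification $C_2(M)$, obtained from $M\times M$ by blowing up
$(\infty,\infty)$, then $\infty\times M$, $M\times\infty$ and the
diagonal. The direction from the first point to the second, measured
using $\tau$, gives a map $\partial C_2(M)\to S^2$.

We call a form on pairs of points {\bf odd} if it changes sign when the
points are exchanged.

\begin{defn}
A {\bf propagator} is a closed odd 2-form $\omega$ on $C_2(M)$ whose
restriction to the boundary is the pullback of $\omega_{S^2}$.
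\end{defn}

Propagators exist, and the integral of any propagator over a product of
two disjoint knots is their linking number. Given a link $L$, we set
\begin{equation} \label{I}
I(M,L,\omega)=\sum_\Gamma\frac{\Gamma}{|\Aut\Gamma|}
\int_{C_\Gamma}\bigwedge_e\omega_e .
\end{equation}
Here $\Gamma$ runs over diagrams on $L$ with no legs and no edge from a
vertex to itself. The space $C_\Gamma$ consists of the ways to place the
vertices at distinct points of $M-\{\infty\}$, with the univalent ones
on $L$ in the given order. The form $\omega_e$ is $\omega$ evaluated at
the two ends of the edge $e$.

To orient $C_\Gamma$, assign one coordinate to each half-edge. A
univalent vertex supplies a coordinate along $L$, and a trivalent vertex
supplies three oriented coordinates in cyclic order. We list the
coordinates in the order in which the half-edges occur in the integrand.
The integrals converge absolutely, since $C_\Gamma$ has a
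compactification on which the forms are smooth.

We take the following result from \cite[Chapters 7--10]{L2}.

\begin{theorem} \label{lescop}
There are universal series of connected diagrams
$\alpha=\frac12\ch+\cdots$ on the interval and
$\beta=\frac1{12}\Theta+\cdots$ in $\A(\emptyset)$ with the following
property. Let the components $L_j$ of a framed link have self-linking
numbers $f_j$, and let $w_j$ be the integral of $\omega$ over ordered
pairs of distinct points of $L_j$. Then
\[
Z(M,L)=e^{-p_1(\tau)\beta/4}\,I(M,L,\omega)\;\#_j\;e^{(f_j-w_j)\alpha}
\]
depends only on $M$ and the framed link $L$.
\end{theorem}

\noindent
One factor is inserted on each component $L_j$. The integer $p_1(\tau)$
is the signature defect of $\tau$: the relative first Pontryagin number
of a cobordism from the standard $\R^3$, trivial at infinity, minus
three times its signature.

\subsection{The LMO invariant}

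Let $\ZK(L)$ be the Kontsevich integral of a framed link in $S^3$,
normalized to be compatible with composition and doubling of tangles
\cite{LM}. Let $\nu$ be its value on the unknot with framing zero.

Suppose that $D=e^{fx^2/2}P$, where $f\ne0$ and $P$ is free of struts
$x^2$. The {\bf formal Gaussian integral} of $D$ is
\[ \int D\,dx=\langle e^{-x^2/2f},P\rangle_x . \]
Let $U_\pm$ be the integral of $\nu\#\ZK(O_\pm)$, where $O_\pm$ is the
unknot with framing $\pm1$. We write $M_K$ for the result of surgery on
a framed knot or link $K\subset M$.

\begin{theorem}[\cite{LMO,BGRT}] \label{lmo}
There is an invariant $\ZL(M,L)$ of framed links in rational homology
spheres such that $\ZL(S^3,L)=\ZK(L)$, and
\[
\ZL(M_K,L)=U_{\sgn f}^{-1}\int\nu\#\ZL(M,K\cup L)\,dx
\]
whenever the knot $K$, colored $x$, has self-linking number $f\ne0$.
\end{theorem}

\noindent
This is the \AA rhus normalization of the invariant. When $L$ is empty,
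its part of degree $n$ is $|H_1(M;\mathbb Z)|^{-n}$ times that of the
original invariant of \cite{LMO}. One usually integrates over all the
components of a surgery link at once. The Fubini theorem for formal
Gaussian integrals \cite[Part II]{BGRT} lets us take them one at a time.

After cutting each component of $L$ open, both $Z$ and $\ZL$ are
represented by group-like series. For $Z$ this is the ordinary Fubini
theorem. Both have strut part $\exp(\frac12\sum l_{ij}x_ix_j)$, where
$(l_{ij})$ is the linking matrix. If a component $K$ has self-linking
number $f$, we write $K^\circ$ in its place to indicate that the
invariant has been multiplied along $K$ by $e^{-f\ch/2}$. The result has
no struts with both ends on $K$.

\section{The Anomaly} \label{anomaly}

Write $\R^3=\C\times\R$. Let $\Gamma$ be a connected diagram without
legs on two intervals, meeting both of them. Consider the space of pairs
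consisting of a unit complex number $a$ and a configuration of $\Gamma$
on the lines $\{0\}\times\R$ and $\{a\}\times\R$, taken modulo vertical
translation. Each edge has a direction in $S^2$. Let $h(\Gamma)$ be the
integral over this space of the product of the pullbacks of
$\omega_{S^2}$ along these directions.

This integral converges absolutely. Indeed, its integrand is the
pullback of a volume form along a semialgebraic map between manifolds of
equal dimension, and the finite fibers of such a map have bounded size.

The next result is due to Poirier \cite{P}; see also \cite{L1} and
\cite[Chapters 12--17]{L2}. In it $\Delta$ denotes doubling of the interval.

\begin{theorem} \label{poirier}
We have
\[
\Delta\alpha-\alpha\otimes1-1\otimes\alpha
=\sum_\Gamma\frac{h(\Gamma)}{|\Aut\Gamma|}\,\Gamma .
\]
Moreover, if $\alpha=\frac12\ch$, then $Z(S^3,L)=\ZK(L)$ for every
framed link $L$.
\end{theorem}

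\noindent
The equation comes from computing the logarithm of the invariant of a
full twist in two ways. The left side is obtained by doubling a framed
strand. The right side is obtained from the holonomy of Poirier's
connection, which on two strands is a constant times $d\arg a$.

We shall show that the integrals $h(\Gamma)$ vanish one at a time. The
reason is the following fact about hyperplane arrangements.

\begin{lemma} \label{vanishing}
Let $z_1,\dots,z_n$ be nonzero linear functions spanning the dual of
$\C^d$, with $n>d$. Let $Y$ be the complement of their kernels, and put
$\rho_i=\log|z_i|$ and $\varphi_i=\arg z_i$. Then
\[
\int_Y F(\rho)\,d\varphi_1\wedge\cdots\wedge d\varphi_n
\wedge\bigwedge_{i\in S}d\rho_i=0
\]
for every smooth compactly supported function $F$ on $\R^n$ and every
set $S$ of $2d-n$ indices.
\end{lemma}

\pf
The form $d\rho_i+\sqrt{-1}\,d\varphi_i$ is holomorphic. So the complex
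structure, acting on the real cotangent space, exchanges $d\rho_i$ and
$d\varphi_i$ up to sign. It has determinant one, so it fixes every form
of top degree. Up to a constant sign, the integrand therefore equals
\[
\rho^*(F\,d\rho_1\wedge\cdots\wedge d\rho_n)
\wedge\bigwedge_{i\in S}d\varphi_i .
\]

The map $\rho\colon Y\to\R^n$ is proper because the $z_i$ span the dual
space, and the second factor is closed. By Stokes' theorem, the integral
depends only on the class of $F\,d\rho_1\wedge\cdots\wedge d\rho_n$ in
the compactly supported cohomology of $\R^n$. Since $n>d$, some $z_j$ is
a linear combination $\sum_{i\ne j}c_iz_i$ of the others. Hence $\rho$
misses the nonempty open set where
$e^{\rho_j}>\sum_{i\ne j}|c_i|e^{\rho_i}$. Our class has a
representative supported in this set, and so the integral is zero.
\qed

\begin{proposition} \label{h}
If $\Gamma$ has a trivalent vertex, then $h(\Gamma)=0$.
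\end{proposition}

\pf
Suppose $\Gamma$ has $k\ge1$ trivalent vertices and $\ell\ge2$ univalent
ones. It has $n=(3k+\ell)/2$ edges, and $n>d$ where $d=k+1$.

Instead of requiring $|a|=1$, let $a$ be any nonzero complex number and
divide by dilations. A configuration then has horizontal coordinates in
$\C^d$, namely $a$ and the positions of the trivalent vertices. It also
has a vector of heights in $\R^{k+\ell}/\R$. We use the dilations to put
this vector on the unit sphere.

Write $(z_e,t_e)\in\C\times\R$ for the vector along the edge $e$. Each
$z_e$ is a linear function of the horizontal coordinates alone, and it is
nonzero because $e$ has a trivalent end. These functions span the dual of
$\C^d$, since $\Gamma$ is connected and meets both lines. Up to sets of
measure zero, the domain of integration is thus a product $Y\times H$.
Here $Y$ is as in Lemma \ref{vanishing}, and $H$ is an open subset of the
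sphere of heights on which no $t_e$ vanishes.

Since $\omega_{S^2}$ is invariant under rotation about the vertical axis,
the form belonging to $e$ is
\[
\sgn(t_e)\;g(\rho_e-\log|t_e|)\;(d\rho_e-d\log|t_e|)\wedge d\varphi_e
\]
for a smooth function $g$. Multiply the product of these forms by a
compactly supported smooth function of $\rho$, fix a point of $H$, and
integrate over $Y$. Every term in the expansion of the product contains
all the forms $d\varphi_e$, so each term integrates to zero by Lemma
\ref{vanishing}. By Fubini's theorem the integral over $Y\times H$ is
zero. Now let the cutoff increase to one, and use dominated convergence.
\qed

\begin{theorem} \label{links}
The anomaly is $\alpha=\frac12\ch$. Hence $Z(S^3,L)=\ZK(L)$ for every
framed link $L$.
\end{theorem}

\pf
Let $\alpha_n$ be the part of degree $n>1$, viewed in $\B$. A connected
diagram of this degree on two intervals has a trivalent vertex. So
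Theorem \ref{poirier} and Proposition \ref{h} give
\[ \alpha_n(x+y)=\alpha_n(x)+\alpha_n(y). \]
Putting $y=x$ shows that the part of $\alpha_n$ with $j$ legs is killed
by $2^j-2$. The part with one leg is zero by (J3), so $\alpha_n=0$. The
second statement now follows from Theorem \ref{poirier}.
\qed

\section{Surgery} \label{surgery}

To pass from $S^3$ to other manifolds we need to know how $Z$ changes
under surgery. We first arrange the parallelizations, then the
propagators, and finally the integrals.

\subsection{Parallelizations}

Let $\Sigma=\R^2/\mathbb Z^2$, with coordinates $(m,l)$ and area form
$v=dm\wedge dl$. The {\bf neck} is $\Sigma\times\R$, with third
coordinate $t$ and orientation $v\wedge dt$. Let $N$ and $N'$ be solid
tori with boundary $\Sigma$, such that the $m$-circle bounds in $N$ and
the $l$-circle bounds in $N'$. A framed knot has a tubular neighborhood
identified with $N$, and surgery replaces $N$ by $N'$.

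Embed $N$ in $\R^3$ around an unknot with framing zero. After a homotopy,
the standard parallelization restricts to a parallelization $\tau_N$ that
agrees near the boundary with a $t$-invariant parallelization
$\tau_\Sigma$ of the neck. The spin structure induced on the $l$-circle
bounds, because this circle bounds a disc outside $N$. Since also
$\pi_2(\mathrm{SO}(3))=0$, we can extend $\tau_\Sigma$ to a
parallelization $\tau_{N'}$ of $N'$. We fix these choices once and for
all.

Call a framed link in $\R^3$ {\bf even} if all its self-linking numbers
are even. A solid torus has two homotopy classes of parallelizations, and
the class induced around a framed knot in $\R^3$ depends only on the
parity of the framing. So we can deform the standard parallelization to
equal $\tau_N$ around each component of an even link. Replacing $\tau_N$
by $\tau_{N'}$ then parallelizes the result of surgery on any sublink.

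For the rest of this section, $J\cup K$ is an even link, $K$ is a knot,
and $M=S^3_J$ is a rational homology sphere. We assume that the
self-linking number $f\in\mathbb Q$ of $K$ in $M$ is nonzero. We write
\[ M=N\cup E,\qquad M_K=N'\cup E, \]
and let $L$ be a framed link in $E$. The construction above gives
parallelizations $\tau$ for $M$ and $\tau'$ for $M_K$ that agree on $E$.
The trace of the surgery has signature $\sgn f$, and its relative
Pontryagin class is supported near the handle. Therefore
\begin{equation} \label{p1}
p_1(\tau')-p_1(\tau)=c_0-3\sgn f,
\end{equation}
where $c_0$ depends only on $\tau_N$ and $\tau_{N'}$.

\subsection{Propagators}

Given forms $a$ and $b$, we write $a\bx b$ for the form $a(p)\wedge b(q)$
on pairs $(p,q)$. If $a$ is a closed 1-form, then $a\bx a$ is closed and
odd, and it vanishes on the diagonal. We extend the word `propagator' to
open manifolds such as the neck, with no condition imposed along the ends
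of the neck.

\begin{lemma} \label{neck}
The neck has a propagator $\omega_\Sigma$ for $\tau_\Sigma$ such that:
\begin{itemize}
\item[(a)] $\omega_\Sigma$ is pulled back from the quotient by
simultaneous translation of both points in the $t$ direction,
\item[(b)] $\omega_\Sigma=1\bx v+dl\bx dm$ wherever $t(q)-t(p)\ge1$.
\end{itemize}
\end{lemma}

\pf
Blow up the origin of $\Sigma\times\R$. The resulting sphere is
homologous to $\Sigma\times\{1\}-\Sigma\times\{-1\}$. So there is a closed
2-form equal to $\omega_{S^2}$ on this sphere and to $\pm v/2$ where
$\pm t\ge1$. By averaging, we may assume it changes sign under inversion
in the origin. Pull it back along $(p,q)\mapsto q-p$. Where
$t(q)-t(p)\ge1$, the result is
\[ \tfrac12(1\bx v+v\bx1+dl\bx dm-dm\bx dl). \]
Now add the closed odd form
\[ \tfrac12(1\bx v-v\bx1+dl\bx dm+dm\bx dl), \]
which vanishes on the diagonal. This gives (a) and (b), but with the
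boundary value belonging to the constant parallelization.

That boundary value and the one for $\tau_\Sigma$ are closed forms on
$\Sigma\times S^2$. Both change sign under the antipodal map, and they
have the same integral over $S^2$. So they differ by $d\xi$ for an odd
1-form $\xi$. Extend $\xi$ to an odd form on the quotient in (a),
supported near the boundary, and correct by $d\xi$.
\qed

Next we attach half of the neck to each of our three pieces, keeping the
same names for them. Thus $N$ and $N'$ contain $\Sigma\times[-3,\infty)$,
and we extend $t$ to be less than $-3$ elsewhere. Likewise $E$ contains
$\Sigma\times(-\infty,3]$, and $t>3$ elsewhere. The links and the point
$\infty$ lie outside the necks.

Fix closed 1-forms $\eta$ on $N$ and $\eta'$ on $N'$ that equal $dl$ and
$dm$, respectively, on the neck. Linking number with $K$ is represented
by a closed 1-form $\theta$ on $E$ that vanishes near $\infty$ and satisfies
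\[ \theta=dm+f\,dl \]
on the neck. We also need a closed 2-form $\sigma$ on $E$, blown up at
$\infty$, that equals $v$ on the neck and $\omega_{S^2}$ on the sphere at
infinity. Such forms exist because these two surfaces are homologous and
together bound a connected manifold.

\begin{lemma} \label{pieces}
For a suitable choice of $\sigma$, there are propagators $\omega_N$,
$\omega_{N'}$ and $\omega_E$ with the following property. Suppose that one
of the points $p,q$ has $t\ge0$, in the case of $N$ or $N'$, or has
$t\le0$, in the case of $E$. Then the propagator is given by this table:
\[
\begin{array}{c|c|c}
 & \text{both points in the neck} & t(q)-t(p)\ge1\\ \hline
\omega_N & \omega_\Sigma & 1\bx v+\eta\bx dm\\
\omega_{N'} & \omega_\Sigma-dl\bx dm-dm\bx dl & 1\bx v-\eta'\bx dl\\
\omega_E & \omega_\Sigma+f\,dl\bx dl & 1\bx\sigma+dl\bx\theta
\end{array}
\]
\end{lemma}

\pf
By Lemma \ref{neck}, the two entries of each row agree where both apply.
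Together with oddness they define a closed form near the set of pairs in
question, and this form has the required boundary values. Extend it to any
odd form having the required boundary values everywhere. The differential
of the extension is a relative cocycle, and we need its class to vanish.

Let $Y$ be the compact piece, and let $D$ be its boundary, together with
$\infty$ when $Y=E$. By excision, our class lies in the odd part of
\[ H^3(Y\times Y,\;D\times Y\cup Y\times D\cup\text{diagonal}). \]
Exchanging the points acts trivially on the diagonal. So this odd part is
the same as the odd part of $H^*(Y,D)\otimes H^*(Y,D)$ in degree 3. For a
solid torus, $H^0(Y,D)=H^1(Y,D)=0$, and we are done.

For $E$, we have $H^0(Y,D)=0$, while $H^1(Y,D)$ and $H^2(Y,D)$ are
one-dimensional. The first is spanned by $d\psi$, where $\psi$ is supported
in the neck and equals one for $t\le2$. The second is spanned by a closed
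2-form $\kappa$ supported away from the neck and from $\infty$. Our class
is therefore a multiple of the class of
\[ d(\psi\bx\kappa-\kappa\bx\psi). \]
Adding $\kappa$ to $\sigma$ changes the prescribed data by the restriction
of $\psi\bx\kappa-\kappa\bx\psi$. So we can make the class vanish by adding
a multiple of $\kappa$ to $\sigma$.
\qed

The first two rows of the table do not involve $f$, $E$ or $L$. We fix
$\omega_N$ and $\omega_{N'}$ once and for all.

Now shift the coordinate $t$ on $E$ by a large number $T$ and glue, so that
$M$ and $M_K$ contain the neck $\Sigma\times[-3,T+3]$. This changes neither
$p_1(\tau)$ nor $p_1(\tau')$. We define propagators $\omega$ on $M$ and
$\omega'$ on $M_K$ by oddness and the following table:
\begin{equation} \label{glued}
\begin{array}{c|c|c}
 & \omega & \omega'\\ \hline
t(p),t(q)<T & \omega_N+f\,\eta\bx\eta & \omega_{N'}-f^{-1}\eta'\bx\eta'\\
t(p),t(q)>0 & \omega_E & \omega_E-f^{-1}\theta\bx\theta\\
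t(p)<T,\ \ t(q)>\max(0,t(p)+1) & 1\bx\sigma+\eta\bx\theta
 & 1\bx\sigma-f^{-1}\eta'\bx\theta
\end{array}
\end{equation}
The entries in each column agree on overlaps. For $\omega$ this is
immediate from Lemma \ref{pieces}. For $\omega'$ it follows from that
lemma and two identities on the neck:
\begin{align*}
dl-f^{-1}\theta&=-f^{-1}dm,\\
f\,dl\bx dl-f^{-1}\theta\bx\theta&=-dl\bx dm-dm\bx dl-f^{-1}dm\bx dm .
\end{align*}

\subsection{Gluing}

We now define integrals on the pieces. Given a piece $Y$, a link in it, a
propagator $\omega_Y$ and a 1-form $\gamma$, define
$I(Y,\omega_Y,\gamma)$ by formula (\ref{I}), but allowing legs of color
$y$. Struts are excluded. A leg is not placed anywhere. Instead it
contributes the form $\gamma$, evaluated at the vertex to which it is
joined. The orientation rule is unchanged: each half-edge at a placed
vertex accounts for one coordinate and for one degree of the integrand.

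With $K$ as the core of $N$, no link in $N'$, and $L$ in $E$, we set
\begin{align*}
W(f)&=I(N,\;\omega_N+f\,\eta\bx\eta,\;\eta),\\
W'(f)&=I(N',\;\omega_{N'}-f^{-1}\eta'\bx\eta',\;-f^{-1}\eta'),\\
V&=I(E,\;\omega_E,\;\theta).
\end{align*}

\begin{proposition} \label{gluing}
These integrals converge. In any given degree, and for $T$ large enough,
\begin{align*}
I(M,K\cup L,\omega)&=\langle W(f),V\rangle_y,\\
I(M_K,L,\omega')&=\langle e^{-y^2/2f}\,W'(f),V\rangle_y .
\end{align*}
\end{proposition}

\pf
Consider a diagram on $K\cup L$ with $r$ vertices, and take $T>2r+1$. We
claim that its integrand vanishes at any configuration in which some vertex
has height $t_0$ with $r<t_0<T-r$.

Each of the intervals $[0,t_0]$ and $[t_0,T]$ contains a gap of length
greater than one in which no vertex has its height. Let $\zeta$ be the
vector field that translates all the vertices between these two gaps in the
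$t$ direction. They are all trivalent, as the links avoid the neck. If an
edge has both ends between the gaps, then $\zeta$ lies in the kernel of its
form by Lemma \ref{neck}(a). If it has just one end there, its form is given
by the last row of (\ref{glued}). Then $\zeta$ is again in the kernel,
because on the neck $\eta$, $\theta$ and $\sigma$ are pulled back from
$\Sigma$. The remaining edges do not move. A form of top degree with a
nonzero vector in its kernel is zero, which proves the claim.

The same argument works for $M_K$. It also works on each piece, using a
single gap, and shows that the integrand vanishes as soon as a vertex lies
more than $r$ units along the half-infinite neck. So the integrals on the
pieces converge, and we may truncate them at that depth.

We are left with configurations whose vertices fall into an inner group,
with $t\le r$, and an outer group, with $t\ge T-r$. An edge between the
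groups carries the form $1\bx\sigma+\eta\bx\theta$. Expand the product of
these forms. The dimension of the space of inner configurations is the
number of half-edges at inner vertices. If any edge uses the term
$1\bx\sigma$, the inner form has degree less than this dimension, and the
term vanishes. So every such edge carries $\eta\bx\theta$, and may be cut
into two legs.

The integral is now a product of an inner and an outer integral. No sign
appears, since reordering half-edges changes the orientation and the
integrand in the same way. A diagram with its vertices divided into two
groups is the same as a pair of diagrams with a bijection between their
legs, so the symmetry factors agree. This proves the first formula.

In the same way,
\[
I(M_K,L,\omega')
=\langle W'(f),\,I(E,\;\omega_E-f^{-1}\theta\bx\theta,\;\theta)\rangle_y .
\]
Expand the propagator on $E$, and cut each edge carrying
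$-f^{-1}\theta\bx\theta$ into two legs. Gluing these legs back together is
contraction with $e^{-y^2/2f}$, which gives the second formula.
\qed

\subsection{Kernels}

The series $V$ depends on many choices, but it occurs in both formulas of
Proposition \ref{gluing}. We can therefore eliminate it. The outcome is
best described as follows.

\begin{defn}
A {\bf kernel} is a function from the nonzero rational numbers to $\B$ of
the form
\[ u(f)=\exp\bigl(-x^2/2f+b(f)+b_*\sgn f\bigr), \]
where:
\begin{itemize}
\item $b(f)$ is a series of connected diagrams with trivalent vertices,
whose coefficients are Laurent polynomials in $f$,
\item $b_*$ is a series of connected closed diagrams, independent of $f$.
\end{itemize}
An invariant $F$ {\bf has kernel} $u$ if
\[ F(M_K,L)=\langle u(f),F(M,K^\circ\cup L)\rangle_x \]
for all $M$, $K$ and $L$ of the sort considered in this section.
\end{defn}

\begin{theorem} \label{Zkernel}
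The invariant $Z$ has a kernel, with $b_*=\frac34\beta$.
\end{theorem}

\pf
We first insert the corrections from Theorem \ref{lescop}. On passing from
$\omega$ to $\omega'$, the numbers $f_j$ and $w_j$ for a component $L_j$
both change by $-f^{-1}(\int_{L_j}\theta)^2$. So the correction along $L$
is the same in $M$ and $M_K$, and we absorb it into $V$.

For $K$, the number $w$ equals $w_0+f$, where $w_0$ depends only on
$\omega_N$. Cut $K$ open at a point, give it the color $x$, and put
\[ W^\circ(f)=W(f)\,\#\,e^{-(w_0+f)\ch/2}. \]
Theorem \ref{links} and Proposition \ref{gluing} give
\begin{align}
Z(M,K^\circ\cup L)&=e^{-p_1(\tau)\beta/4}\,\langle W^\circ(f),V\rangle_y,
\label{before}\\
Z(M_K,L)&=e^{-p_1(\tau')\beta/4}\,\langle e^{-y^2/2f}W'(f),V\rangle_y.
\label{after}
\end{align}
The series $W^\circ(f)$ and $W'(f)$ depend on $(M,K,L)$ only through $f$.
Their coefficients are polynomials in $f$ and in $f^{-1}$, respectively.
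Both are group-like by Fubini's theorem. The strut part of $W^\circ(f)$ is
$e^{xy}$, since $\int_K\eta=1$ and we have cancelled the struts $x^2$.

Consider the linear map
\[ P_f\colon\B\to\B,\qquad P_f(u)=\langle u,W^\circ(f)\rangle_x, \]
whose values have color $y$. Contraction with $e^{xy}$ merely renames $x$ as
$y$. Every other connected diagram in $W^\circ(f)$ has a trivalent vertex,
and by (J3) it has at least as many trivalent vertices as $x$-legs. Gluing
it on removes one leg of $u$ for each of its $x$-legs, and so cannot lower
the degree. Thus $P_f-1$ never lowers the degree, and always raises the
number of trivalent vertices. It is therefore nilpotent below any given
degree. Hence $P_f$ is invertible, and the coefficients of its inverse are
polynomials in $f$. By (J4), $P_f$ preserves the coproduct, and so does its
inverse.

It follows that
\[
u(f)=e^{(3\sgn f-c_0)\beta/4}\;P_f^{-1}\bigl(e^{-y^2/2f}W'(f)\bigr)
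\]
is group-like with strut part $e^{-x^2/2f}$, and is a kernel. Contracting it
with (\ref{before}) and using (\ref{p1}), we obtain (\ref{after}). We may do
the two contractions in either order, since only finitely many terms
contribute in each degree.
\qed

The corresponding fact on the other side is formal.

\begin{proposition} \label{LMOkernel}
The invariant $\ZL$ has a kernel, with $b_*=\frac12\log(U_-/U_+)$.
\end{proposition}

\pf
Put
\[ u(f)=U_{\sgn f}^{-1}\int\nu\,\#\,e^{f\ch/2}\,\#\,e^{xy}\,dx , \]
where the products are along the interval $x$. This is a group-like series
in the color $y$, with strut part $e^{-y^2/2f}$. The coefficients of the
integral are Laurent polynomials in $f$, so $u$ is a kernel.

Contract it with $\ZL(M,K^\circ\cup L)$, where $K$ has color $y$. This
series has no struts $y^2$, so the contraction creates no struts $x^2$ and
commutes with the integral. It replaces $e^{xy}$ by $\ZL(M,K^\circ\cup L)$,
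with $K$ now colored $x$. We obtain the formula in Theorem \ref{lmo}.
\qed

\section{Comparing the Invariants} \label{comparison}

We now have two invariants that agree in $S^3$, each with a kernel. A
manifold has many surgery presentations, and a kernel must give the same
answer for all of them. Three tests of this kind turn out to be enough.

\begin{theorem} \label{main}
For every framed link $L$, possibly empty, in a rational homology sphere $M$,
\[ Z(M,L)=\ZL(M,L). \]
\end{theorem}

\pf
Call an ordered even link $J$ {\it regular} if all the leading principal
minors of its linking matrix are nonzero. Surgery on its components, one at
a time, then passes only through rational homology spheres. When its turn
comes, the $i$th component has a self-linking number $f_i\ne0$, the ratio of
two consecutive minors. By Theorem \ref{links}, either invariant of
$(S^3_J,L)$ is obtained from $\ZK(J\cup L)$ by applying its kernel
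repeatedly.

Every closed 3-manifold is the result of surgery on an even link
\cite[Section 5.7]{GS}. For a rational homology sphere we can make this link
regular. Indeed, handle slides preserve evenness and realize every change of
basis in $\mathrm{SL}_n(\mathbb Z)$. This group is Zariski dense in
$\mathrm{SL}_n$, and regularity is a nonempty Zariski open condition because
the linking matrix is nonsingular and can be diagonalized over $\mathbb Q$.
So it suffices to show that the kernels of Theorem \ref{Zkernel} and
Proposition \ref{LMOkernel} are equal.

Suppose they are not. Let $k\ge1$ be the least number of trivalent vertices
at which their logarithms differ for some $f$, and write that part of the
difference as
\[ \delta(f)=\delta_0(f)+\delta_*\sgn f . \]
Here $\delta_*$ is closed, and $\delta_0$ is a Laurent polynomial with values
in the finite-dimensional space of connected diagrams with $k$ trivalent
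vertices.

We work modulo diagrams with more than $k$ trivalent vertices. Neither a
contraction nor a change of framing removes trivalent vertices. So for
regular $J$, the difference $Z(S^3_J,L)-\ZL(S^3_J,L)$ is a sum of one term
for each component of $J$. In the $i$th term we insert $\delta(f_i)$ into the
$i$th kernel, and replace everything else by its strut part.

\medskip\noindent
{\it First test.} Let $J=K_1\cup K_2$ be the positive Hopf link with framings
$a$ and $0$, where $a$ is even and nonzero. Let $L$ be a meridian of $K_1$
with framing zero. Then $f_1=a$, $f_2=-1/a$ and $S^3_J=S^3$. By Theorem
\ref{links}, the difference must vanish.

Give $K_2$ the color $x$ and $L$ the color $y$. Write $\delta(f)[z]$ for
$\delta(f)$ with its color replaced by a linear combination $z$ of colors.
After the first surgery, both invariants have strut part $e^{-(x+y)^2/2a}$,
and their difference is this series times $\delta(a)[x+y]$. Passing to
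$K_2^\circ$ changes the exponential to $e^{-xy/a-y^2/2a}$. After the second
surgery the difference is therefore
\[
\bigl\langle e^{ax^2/2}\,\delta(-1/a)[x],\;e^{-xy/a-y^2/2a}\bigr\rangle_x
+\bigl\langle e^{ax^2/2},\;\delta(a)[x+y]\,e^{-xy/a-y^2/2a}\bigr\rangle_x .
\]

In both terms the struts $y^2$ cancel. The first term equals
$\delta(-1/a)[-y/a]$. In the second, a leg of $\delta(a)$ can end up with
color $y$ in two ways: directly, with weight $1$, or through two struts,
with weight $a\cdot(-1/a)=-1$. These cancel, so the second term has no legs.

Since $\B\cong\A(S^1)$, the part of $\delta(-1/a)$ that has legs must vanish.
This holds for infinitely many $a$, so $\delta(f)$ is closed for all $f$.
Consequently, for every regular link $J$,
\begin{equation} \label{sum}
Z(S^3_J,\emptyset)-\ZL(S^3_J,\emptyset)\equiv\sum_i\delta(f_i).
\end{equation}
For the Hopf link above this gives $\delta_0(a)+\delta_0(-1/a)=0$, which must
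then be an identity of Laurent polynomials.

\medskip\noindent
{\it Second test.} Take the Hopf link with even framings $a,b\ge2$, and
order its components in both ways. All the numbers $f_i$ are positive, so
(\ref{sum}) gives
\[
\delta_0(a)+\delta_0\Bigl(\frac{ab-1}{a}\Bigr)
=\delta_0(b)+\delta_0\Bigl(\frac{ab-1}{b}\Bigr).
\]
This must be an identity of rational functions of $a$ and $b$. If $\delta_0$
had a pole of order $r>0$ at zero, then comparing leading terms along $ab=1$
would give $a^r=b^r$ on that whole curve, which is false. So $\delta_0$ is a
polynomial. Now $\delta_0(a)=-\delta_0(-1/a)$ forces $\delta_0=0$.

\medskip\noindent
{\it Third test.} The right side of (\ref{sum}) is now $\delta_*$ times the
signature of the linking matrix. The K3 surface has a handle decomposition
without 1-handles or 3-handles \cite[Section 8.3]{GS}. Its 2-handles give an
even link of signature $-16$ on which surgery yields $S^3$, and we may make
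this link regular. Hence $\delta_*=0$.

\medskip\noindent
Thus $\delta=0$, contrary to the choice of $k$.
\qed

The proof also determines the second universal series in Theorem
\ref{lescop}.

\begin{corollary} \label{beta}
We have $\beta=\frac1{12}\Theta$.
\end{corollary}

\pf
Since the kernels agree, $\frac34\beta=\frac12\log(U_-/U_+)$. Bar-Natan and
Lawrence \cite{BL} showed that $U_\pm$ is $e^{\mp\Theta/16}$ times a factor
independent of the sign.
\qed

\noindent
In degree one this recovers the known coefficient $\frac1{12}$, which we have
not used. A closely related statement, about the action of rotations on the
little 3-discs operad, was obtained by Khoroshkin and Willwacher \cite{KW} by
different methods.

\section{Relation to Quantum Groups} \label{quantum}

Let $\g$ be a complex simple Lie algebra, with its invariant form scaled so
that short roots have squared length 2. The skeletal Lie 2-algebra $\g_\hbar$
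of \cite{BC} has Jacobiator
\[ l_3(x,y,z)=\hbar\langle x,[y,z]\rangle . \]
Its coherence law, the Jacobiator identity, reduces to
\[
\langle[w,x],[y,z]\rangle-\langle[w,y],[x,z]\rangle
+\langle[w,z],[x,y]\rangle=0 .
\]
This is precisely the IHX relation.

We can thus evaluate a diagram on a link whose components are labelled by
finite-dimensional representations of $\g$. We put $l_3$ at each trivalent
vertex and the inverse of $\hbar\langle\cdot,\cdot\rangle$ on each edge, and
take traces around the components. A diagram of degree $n$ has $n$ more edges
than trivalent vertices, so it gives a multiple of $\hbar^{-n}$. Evaluating
$Z(M,L)$ in this way, we obtain a series
\[ Z_{\g_\hbar}(M,L)\in\C[[\hbar^{-1}]]. \]
This is the Feynman expansion of Chern--Simons theory about the trivial
connection, with the one-loop factor omitted. Its definition makes no mention
of quantum groups.

We normalize $q$ so that the twist acts on an irreducible $U_q(\g)$-module as
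$q^{c/2}$, where $c$ is the eigenvalue of the Casimir element.

\begin{corollary} \label{qg}
Put $q=e^{1/\hbar}$.
\begin{itemize}
\item[(a)] For every framed labelled link $L$ in $S^3$, the series
$Z_{\g_\hbar}(S^3,L)$ is the Reshetikhin--Turaev invariant of $L$ for
$U_q(\g)$.
\item[(b)] For every rational homology sphere $M$,
\[ Z_{\g_\hbar}(M,\emptyset)=|H_1(M;\mathbb Z)|^{r}\,\tau^{\g}(M), \]
where $r$ is the number of positive roots, and $\tau^\g$ is the perturbative
invariant, or Ohtsuki series, obtained from the quantum invariants of $M$ at
roots of unity.
\end{itemize}
\end{corollary}

\pf
By Theorem \ref{main} we may replace $Z$ by $\ZL$. Part (a) is then the known
consequence of the Drinfeld--Kohno theorem for the Kontsevich integral
\cite{LM,O2}. Part (b) is the theorem of Kuriya, Le and Ohtsuki \cite{KLO}.
\qed

For an integral homology sphere, Habiro and Le \cite{HL} have shown that
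$\tau^\g(M)$ determines the quantum invariants at roots of unity. So in this
case those invariants, too, are determined by integrals of the Jacobiator.

\begin{example}
{\rm Take $\R^3$ with the cross product as bracket and the triple product as
Jacobiator, the smallest example in \cite{BC}. Its complexification is
$\mathfrak{sl}(2)_\hbar$, up to a rescaling of $\hbar$. By Corollary
\ref{qg}, contracting triple products along graphs, with the configuration
space integrals as weights, yields the colored Jones polynomials of every
link.}
\end{example}

\section{Conclusions} \label{conclusions}

We have seen that the Jacobiator of $\g_\hbar$, the Knizhnik--Zamolodchikov
equation and the quantum group all produce the same invariants, and that the
parameter needs no correction in passing from the first to the others. This
also gives a way to evaluate integrals. For example, the formulas of
\cite{BL} for lens spaces and Seifert fibered rational homology spheres now
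compute the invariant $Z$ of these manifolds in every degree.

Our results concern formal series about the trivial connection on rational
homology spheres. We have not treated other flat connections, or manifolds
with positive first Betti number. The long neck of Section \ref{surgery}
should still be useful there, but new terms will come from the cohomology of
the pieces.

It is also natural to look one dimension higher. An $L_\infty$-algebra with an
invariant inner product can label graphs with vertices of higher valence, and
the corresponding integrals are forms of positive degree on the space of
knots. A loop of knots sweeps out a surface in four dimensions. One may hope
to compare these forms with solutions of the Zamolodchikov tetrahedron
equation, much as we have compared the forms of degree zero with solutions of
the Yang--Baxter equation.

\end{document}
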